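\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\FF}{\mathcal F}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\fy}{\varphi}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Gap eigenvalues and radiative damping]{The gap eigenvalue and radiative damping for geometric wave equations on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

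\begin{abstract}
The $k$-equivariant wave map equation from $\R\times\Hp^2$ to $\mathbb S^2$ and the equivariant $SU(2)$ Yang--Mills equation on $\R\times\Hp^4$ each have a family $Q_\la$ of stationary solutions. Lawrie, Oh and Shahshahani showed that the linearized operator has no eigenvalue for small $\la$ and has a gap eigenvalue for large $\la$. We determine its discrete spectrum for every $\la$ and $k$: a single eigenvalue appears at one critical value $\la_c$ and then decreases to zero at an explicit rate. We then prove that $Q_\la$ is asymptotically stable in the energy space for every $\la\le\la_c$, and for every $\la>\la_c$ outside a locally finite set. The relevant Fermi golden rule, whose order tends to infinity with $\la$, is proved rather than assumed. We also find the order of the lifetime of the resulting metastable states.
\end{abstract}

\maketitle

\section{Introduction}

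This paper treats two equivariant problems: wave maps $\R\times\Hp^2\to\mathbb S^2$, and $SU(2)$ Yang--Mills fields on $\R\times\Hp^4$. Each reduces to
\begin{equation}\label{eq}
\psi_{tt}-\psi_{rr}-\coth r\,\psi_r+\frac{W'(\psi)}{\sinh^2r}=0,\qquad W:=\tfrac12k^2g^2 .
\end{equation}
For wave maps $g(\psi)=\sin\psi$ and $k\ge1$ is the equivariance class. For Yang--Mills $g(\psi)=\psi-\psi^2/2$ and $k=2$.

In both cases there are energy minimizing stationary solutions $Q_\la$, $\la\ge0$, which cover more of the target as $\la$ grows. Lawrie, Oh and Shahshahani \cite{LOS1,LOS2} proved that the linearized operator has neither eigenvalues nor a threshold resonance until $\la$ is somewhat larger than $1$, and obtained asymptotic stability in that range. They also discovered that for large $\la$ there is an eigenvalue in the spectral gap. Two problems were left open. The first is to describe the spectrum in between. The second is their conjecture that every $Q_\la$ is asymptotically stable, the eigenmode being damped by the nonlinearity. We solve the first problem, and we prove the conjecture for all $\la$ outside a set with no finite accumulation point. To our knowledge, no $Q_\la$ carrying an eigenvalue or a resonance was previously known to be asymptotically stable.

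Perturbations are measured in the space $\HH_0$ of pairs $(u_0,u_1)$ with $u_0(0)=u_0(\infty)=0$ and
\[
\|(u_0,u_1)\|_{\HH_0}^2:=\int_0^\infty\Big((\partial_ru_0)^2+u_1^2+\frac{k^2u_0^2}{\sinh^2r}\Big)\sinh r\,dr<\infty .
\]
The linearized operator is
\[
H_\la:=-\partial_r^2-\coth r\,\partial_r+\frac{W''(Q_\la)}{\sinh^2r}\qquad\text{on }L^2(\sinh r\,dr).
\]
It is unitarily equivalent to the operator $H_{V_{\la,k}}$, respectively $H_{W_\la}$, of \cite{LOS2}. Its essential spectrum is $[1/4,\infty)$ and is purely absolutely continuous. A \emph{threshold resonance} is a nonzero solution of $H_\la\phi=\frac14\phi$ for which $\sqrt{\sinh r}\,\phi$ is bounded.

We call $Q_\la$ \emph{asymptotically stable} if the following holds whenever $\de:=\|\vec\psi(0)-(Q_\la,0)\|_{\HH_0}$ is small enough, where $\vec\psi=(\psi,\psi_t)$. There is a global solution of \eqref{eq}, unique in the class described in Section~\ref{s:cauchy}, which stays within $C\de$ of $(Q_\la,0)$, and there are finite energy solutions $u_\pm$ of the free equation $u_{tt}+H_0u=0$ with
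\[
\|\vec\psi(t)-(Q_\la,0)-\vec u_\pm(t)\|_{\HH_0}\to0\qquad\text{as }t\to\pm\infty .
\]

\subsection{$k$-equivariant wave maps}
Here $Q_\la(r)=2\arctan(\la^k\tanh^k(r/2))$, and $Q_1$ covers exactly a hemisphere. Our first result describes the spectrum for all parameters.

\begin{thm}\label{t:spec}
For each $k\ge1$ there is $\la_c=\la_c(k)>1$ with the following properties.
\begin{enumerate}[(i)]
\item If $\la<\la_c$, then $H_\la$ has no eigenvalue and no threshold resonance. If $\la=\la_c$, it has a threshold resonance and no eigenvalue. If $\la>\la_c$, it has no threshold resonance and exactly one eigenvalue $\mu^2(\la)$, which is simple and lies in $(0,1/4)$.
\item The function $\mu^2$ is real analytic and strictly decreasing on $(\la_c,\infty)$, and tends to $1/4$ at $\la_c$. As $\la\to\infty$,
\[
\mu^2\sim\frac1{2\log\la}\quad(k=1),\qquad\mu^2\sim\frac{k^3\sin(\pi/k)}{\pi}\,\la^{2-2k}\quad(k\ge2).
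\]
\item The sequence $\Theta_k:=\la_c(k)^k$ is strictly decreasing.
\end{enumerate}
\end{thm}

\begin{rem}
By (i), the two thresholds $\la_{\sup}$ and $\Lambda_{\inf}$ introduced in \cite{LOS1,LOS2} coincide. Theorems 1.1 and 1.2 of \cite{LOS2} provide constants $1<\Theta_*\le\Theta^*$, independent of $k$, such that there is no eigenvalue for $\la^k<\Theta_*$ and there is one for $\la^k>\Theta^*$. By (iii), the optimal values are $\Theta_*=\lim_k\Theta_k$ and $\Theta^*=\Theta_1$.
\end{rem}

Put $\la_1:=\la_c$, and for $n\ge2$ define $\la_n$ by $\mu(\la_n)=1/(2n)$. For $\la_{N-1}<\la<\la_N$, the first harmonic of the eigenmode to reach the continuous spectrum is the $N$-th. The main result is the following.

\begin{thm}\label{t:stab}
For each $k\ge1$ there is a set $\ZZ\subset(\la_c,\infty)$, having finitely many points in each bounded interval, such that $Q_\la$ is asymptotically stable for every $\la\in[0,\infty)\setminus\ZZ$.
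\end{thm}

The next theorem confirms the existence of the metastable states predicted in \cite{LOS2}.

\begin{thm}\label{t:life}
Let $\la\in(\la_{N-1},\la_N)\setminus\ZZ$ and let $\phi$ be the normalized eigenfunction of $H_\la$. Let $\psi$ have data $(Q_\la+\de\phi,0)$ and put $a(t):=\ang{\psi(t)-Q_\la,\phi}$. For small $\de>0$, the first time $T_\de>0$ at which $\dot a^2+\mu^2a^2$ equals half its initial value satisfies $T_\de\simeq\de^{-(2N-2)}$.
\end{thm}

\begin{rem}
The set $\ZZ$ consists of the points $\la_N$, $N\ge2$, and of the zeros in $(\la_{N-1},\la_N)$ of the Fermi golden rule coefficient $\Gamma_N$ defined in \eqref{Gamma}. We do not know whether such zeros exist. For $\la\in\ZZ$ we obtain only global existence and Lyapunov stability, so the conjecture remains open at these isolated values.
\end{rem}

\begin{rem}
Damping through a nonlinear Fermi golden rule goes back to Sigal \cite{Sig} and Soffer and Weinstein \cite{SW}. The rule is usually a hypothesis when its order is high; see \cite{BC,CM,LLY}. At second order it has been verified for specific kinks and vortices, for example in \cite{KMM,CLY} and, with computer assistance, in \cite{LPPSS}. Analytic dependence on a parameter was used in \cite{KKS} to show that it holds generically for a point interaction.

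Analyticity helps only if one can show that $\Gamma_N\not\equiv0$, and here this is needed for every $N$. We use two observations. First, $\Gamma_N$ has a square root branch point at $\la_{N-1}$. As in the unitarity relations of scattering theory, the difference of its two branches factors. The factors are $\Gamma_{N-1}$ and an integral of three solutions of the linearized equation. Second, the eigenvalue continues analytically through $\la_c$ as an antibound state, which reaches zero energy exactly at the hemisphere $\la=1$. There the integral can be evaluated.
\end{rem}

\begin{rem}
The approximate solution in Section~\ref{s:profile} is a refined profile in the sense of Cuccagna and Maeda \cite{CM}. The linear estimates are smoothing estimates in the tradition of \cite{Kato,KPV}. At $\la=\la_c$ one expects the logarithmic slowdown of pointwise decay found in \cite{LLSS}, but scattering in the energy norm survives. The use of the zero mode $g(Q_\la)$ in comparison arguments comes from \cite{LOS1,LOS2}.
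\end{rem}

\subsection{Equivariant Yang--Mills fields}
Here
\[
Q_\la(r)=\frac{2\la^2\tanh^2(r/2)}{1+\la^2\tanh^2(r/2)},
\]
and the level $\psi=1$ plays the role of the equator. The two models are handled by the same proofs.

\begin{thm}\label{t:ym}
Theorem~\ref{t:spec}(i) and (ii), Theorem~\ref{t:stab} and Theorem~\ref{t:life} hold for the Yang--Mills problem, with the asymptotic formula $\mu^2\sim6\la^{-2}$.
\end{thm}

\subsection{Brief outline of the paper}
Section~\ref{s:pre} fixes coordinates and two solutions of the eigenvalue equation. The spectral statements are proved in Section~\ref{s:spec} and the Fermi golden rule in Section~\ref{s:fgr}. Section~\ref{s:lin} contains the linear estimates, and Section~\ref{s:nl} the proofs of the dynamical statements.

\section{Preliminaries}\label{s:pre}

\subsection{The conformal coordinate}
For $\la>0$ write $Q=Q_\la$ and set
\[
x:=-\log\tanh(r/2),\qquad\ell:=\log\la,\qquad\rho:=\sinh^{-2}x=\sinh^2r .
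\]
The origin is $x=\infty$ and spatial infinity is $x=0$, where $x\sim2e^{-r}$. Equation \eqref{eq} becomes $\rho\psi_{tt}=\psi_{xx}-W'(\psi)$. The function $Q$ depends only on $x-\ell$ and satisfies $Q_x=-kg(Q)$. Let $\nu=1$ for wave maps and $\nu=1/2$ for Yang--Mills. Then
\[
\zeta:=g(Q)=\nu\sech^{1/\nu}(\nu k(x-\ell)),\qquad U:=kg'(Q)=k\tanh(\nu k(x-\ell)).
\]
With primes denoting $x$-derivatives of functions of $x$,
\begin{equation}\label{ids}
\zeta'=-U\zeta,\qquad U'=\nu(k^2-U^2)>0,\qquad V:=W''(Q)=U^2-U'.
\end{equation}
We have $H_\la=\rho^{-1}(-\partial_x^2+V)$ on $L^2(\rho\,dx)$. The eigenvalue equation is $L_E\phi=0$, where
\begin{equation}\label{LE}
L_E:=-\partial_x^2+V-E\rho,\qquad L_E(\zeta y)=\zeta(-y''+2Uy'-E\rho y).
\end{equation}
The quadratic form of $H_\la$ at $\zeta y$ is $\int\zeta^2(y')^2dx$, so $H_\la\ge0$. Since $\zeta(0)\ne0$, zero is not an eigenvalue. If $L_E\phi=0$, then for any $h$
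\begin{equation}\label{green}
\int_{x_1}^{x_2}\phi\,L_Eh\,dx=\big[\phi'h-\phi h'\big]_{x_1}^{x_2}.
\end{equation}

\subsection{The regular solution and the Jost solution}

\begin{lem}\label{l:ode}
Let $E=b(1-b)$ with $\re b>-1/2$, and let $\ell$ lie in a small complex neighborhood of $\R$. The equation $L_E\phi=0$ has solutions $p=p(x;E,\ell)$ and $f_b=f_b(x;\ell)$, holomorphic in the indicated parameters, with
\[
p=e^{-kx}(1+O(e^{-2x}))\quad(x\to\infty),\qquad f_b=x^b(1+O(x^2))\quad(x\to0).
\]
These expansions can be differentiated in $x$. Moreover $|f_b|\lesssim e^{kx}$ for $x\ge1$, and
\begin{equation}\label{pbd}
|p|\lesssim(1+|\log x|)\,x^{\frac12-|\re b-\frac12|}\qquad\text{for }x\le1 .
\end{equation}
All bounds are locally uniform in the parameters.
\end{lem}

\begin{proof}
At infinity $V-E\rho=k^2+O(e^{-2x})$, and Volterra iteration gives $p$ and the bound on $f_b$. At zero, $x^2(V-E\rho)=-E+O(x^2)$ is analytic. The Frobenius series therefore has no linear term, and its recursion divides only by $n(n+2b-1)$ with $n\ge2$. Finally, as a function of $s=-\log x$, $y=x^{-1/2}p$ solves $y_{ss}=((b-\frac12)^2+O(e^{-2s}))y$. Gronwall's inequality gives \eqref{pbd}.
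\end{proof}

The Wronskian $\WW(b,\ell):=f_b'p-f_bp'$ is holomorphic. For real $\ell$ and $\re b>1/2$, it vanishes if and only if $b(1-b)$ is an eigenvalue. There is a threshold resonance if and only if $\WW(1/2,\ell)=0$. For $b$ near the line $\re b=1/2$,
\begin{equation}\label{conn}
(2b-1)\,p=\WW(b,\ell)f_{1-b}-\WW(1-b,\ell)f_b .
\end{equation}
On that line $f_{1-b}=\overline{f_b}$ and $p$ is real. Hence \eqref{conn} shows that $\WW$ can vanish there only at $b=1/2$, and only to first order.

\subsection{Reduction to the half-line}
Put $u:=\psi-Q$ and $v:=\sqrt{\sinh r}\,u$. Then \eqref{eq} reads
\begin{equation}\label{veq}
v_{tt}+\LL v=\NN(v),\qquad\LL:=-\partial_r^2+\frac14+\frac{V-1/4}{\sinh^2r},
\end{equation}
where
\[
\NN(v):=-\sinh^{-3/2}r\,\big(W'(Q+u)-W'(Q)-W''(Q)u\big).
\]
Let $\LL_0$ be the operator for $\la=0$, that is, for $V=k^2$. It has no eigenvalue or resonance \cite[Theorem 1.1]{LOS2}. The difference $\LL-\LL_0$ is a bounded potential of size $O(e^{-2r})$. By Hardy's inequality, the map $\vec u\mapsto\vec v$ is an isomorphism from $\HH_0$ onto $\HH:=H^1_0\times L^2(0,\infty)$. Also $\|u\|_\infty\lesssim\|v\|_{H^1}$ and $\ang{\LL v,v}\simeq\|v\|_{H^1}^2$. For $v,\tilde v$ in a bounded subset of $H^1_0$ we have pointwise
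\begin{equation}\label{Nlip}
|\NN(v)-\NN(\tilde v)|\lesssim\sinh^{-5/2}r\,(|v|+|\tilde v|)\,|v-\tilde v| .
\end{equation}

\section{The operator $H_\la$: analysis of the spectrum}\label{s:spec}

We study the set
\[
\Sigma:=\{(b,\ell)\in(0,1)\times\R:\ \WW(b,\ell)=0\text{ and }p>0\text{ on }(0,\infty)\},
\]
where always $E=b(1-b)$. Its points with $b<1/2$ are antibound states. They are not needed to describe the spectrum, but they are essential in Section~\ref{s:fgr}.

\subsection{Positivity}
Every eigenvalue or resonance belongs to $\Sigma$.

\begin{lem}\label{l:pos}
If $1/2\le b<1$ and $\WW(b,\ell)=0$, then $p>0$.
\end{lem}

\begin{proof}
We construct a strict supersolution on each side of the equator $x=\ell$. Note that $E\rho<1/(4x^2)$.

Let $\ell_+=\max(\ell,0)$ and $h=\zeta\sqrt{x-\ell_+}$. On $(\ell_+,\infty)$ we have $U\ge0$, so $L_Eh>0$ by \eqref{LE}. Suppose that $p$ has a positive zero in $[\ell_+,\infty)$, and let $x_1$ be the largest one. Then \eqref{green} gives $0<\int_{x_1}^\infty pL_Eh=-p'(x_1)h(x_1)\le0$, which is absurd.

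If $\ell>0$, let $h=|U|\sqrt x$ on $(0,\ell)$. By \eqref{ids},
\[
L_Eh=\Big((2\nu-1)U'+U^2+\frac1{4x^2}-E\rho\Big)h+\frac{U'}{\sqrt x}>0 .
\]
Suppose that $f_b$, which is a multiple of $p$, has a first zero $x_1<\ell$. As $x\to0$,
\[
f_b'h-f_bh'=(b-\tfrac12)|U(0)|x^{b-1/2}+O(x^{b+1/2})\to0 .
\]
So $0<\int_0^{x_1}f_bL_Eh=f_b'(x_1)h(x_1)<0$, again a contradiction.
\end{proof}

\begin{lem}\label{l:mono}
Let $(b,\ell)\in\Sigma$. Then $\ell>0$, and no other point of $\Sigma$ has the same $b$. Moreover $\int_0^\infty\partial_\ell V\,p^2dx<0$ and $\partial_\ell\WW(b,\ell)\ne0$.
\end{lem}

\begin{proof}
If $\ell\le0$, then $h=\zeta x^b$ satisfies $L_Eh=E(x^{-2}-\rho)h+2bUh/x>0$. Since $p'h-ph'$ is $O(x^{2b})$ at zero and vanishes at infinity, this contradicts \eqref{green}.

Put $q:=p'/p+U$. By \eqref{green} with $h=\zeta$, we have $\zeta pq=E\int_x^\infty\rho\zeta p$, so $q>0$. Also $q=b/x+O(1)$ at zero, $q$ is bounded at infinity, and
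\[
q'=-q^2+2Uq-E\rho .
\]
Suppose $(b,\ell_1),(b,\ell_2)\in\Sigma$ with $\ell_1<\ell_2$. With the obvious notation, $U_1>U_2$ and
\[
\big(p_1p_2(q_1-q_2)\big)'=(U_1-U_2)(q_1+q_2)p_1p_2>0 .
\]
This is impossible, because $p_1p_2(q_1-q_2)$ vanishes at both ends.

Let a dot denote $\partial_\ell$. Since $\dot U=-U'<0$, an integration by parts gives
\[
\int\dot Vp^2=\int(2U\dot U-\dot U')p^2=2\int\dot Uqp^2<0 .
\]
Finally, write $p=Cf_b$ at the point considered. Differentiating the equation in $\ell$ gives
\[
\dot f_b'f_b-\dot f_bf_b'=\int_0^x\dot Vf_b^2,\qquad\dot pp'-\dot p'p=\int_x^\infty\dot Vp^2 .
\]
Hence $\dot\WW=C^{-1}\int_0^\infty\dot Vp^2\ne0$.
\end{proof}

\subsection{The bottom of the spectrum for large $\la$}

\begin{lem}\label{l:bottom}
As $\la\to\infty$, the number $E_0(\ell):=\inf\sigma(H_\la)$ obeys the asymptotic formulas stated for $\mu^2$ in Theorems~\ref{t:spec} and~\ref{t:ym}.
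\end{lem}

\begin{proof}
The constants in this proof are independent of $\ell\ge1$. Let $B(x):=\int_0^x\zeta^{-2}$. Since $\zeta\simeq e^{-k|x-\ell|}$, we have $|B(x)-B(\ell)|\lesssim\zeta(x)^{-2}$.

If $y\in C_c^\infty(0,\infty)$ and $\int\zeta^2(y')^2=1$, then $y^2\le B$. Hardy's inequality and $|\zeta'|\le k\zeta$ give $\int_0^1\rho\zeta^2y^2\lesssim1$. Therefore $E_0^{-1}\le\int_1^\infty\rho\zeta^2B+O(1)$. Conversely, the test function $y=\min(B,B(\ell))$ gives
\[
E_0^{-1}\ge\frac1{B(\ell)}\int_1^\infty\rho\zeta^2y^2\ge\int_1^\infty\rho\zeta^2\big(B(\ell)-2|B-B(\ell)|\big).
\]
Together these yield
\[
E_0^{-1}=B(\ell)\int_1^\infty\rho\zeta^2dx+O(1).
\]
In both models $B(\ell)\sim\la^{2k}/(8k)$. For $k=1$, $\int_1^\infty\rho\zeta^2\sim16\la^{-2}\ell$. For $k\ge2$, dominated convergence gives
\[
\la^2\int_1^\infty\rho\zeta^2dx\to4\nu^2\int_\R e^{-2s}\sech^{2/\nu}(\nu ks)\,ds .
\]
The limit is $8\pi/(k^2\sin(\pi/k))$ for wave maps and $8/3$ for Yang--Mills.
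\end{proof}

\subsection{The curve of positive solutions}

\begin{prop}\label{p:curve}
The set $\Sigma$ is the graph of a real analytic function $\ell:(0,1)\to(0,\infty)$. One has $\ell(b)\to0$ as $b\to0$, $\ell'(b)>0$ for $b>1/2$, and $\ell(b)\to\infty$ as $b\to1$.
\end{prop}

\begin{proof}
Within the real zero set of $\WW$, the condition $p>0$ is closed, because zeros of $p$ are simple. It is also open. Indeed, $p$ is a multiple of $f_b$ there, so by Lemma~\ref{l:ode} it has no zeros in locally uniform neighborhoods of $0$ and $\infty$.

At $b=0$, $p$ is a positive multiple of $\zeta$, and
\[
\WW(0,\ell)=-p'(0)=-k\tanh(\nu k\ell)\,p(0).
\]
This has a simple zero at $\ell=0$. Thus a curve of zeros of $\WW$ passes through $(0,0)$, and it lies in $\Sigma$ for small $b>0$.

The projection of $\Sigma$ to $(0,1)$ is therefore nonempty. It is open by Lemma~\ref{l:mono} and the implicit function theorem. A positive solution of $L_Ep=0$ forces $E_0(\ell)\ge E$. So by Lemma~\ref{l:bottom} and $\ell>0$, the coordinate $\ell$ is bounded on $\Sigma$ when $b$ stays in a compact subset of $(0,1)$. Hence the projection is also closed, and it equals $(0,1)$. By Lemma~\ref{l:mono}, $\Sigma$ is an analytic graph.

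For $b>1/2$, differentiate the eigenvalue equation along the graph and pair with $p$. This gives $(1-2b)\int\rho p^2=\ell'(b)\int\partial_\ell V\,p^2$, so $\ell'(b)>0$. A finite limit of $\ell(b)$ at $b=1$ would make zero an eigenvalue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:spec} and of the spectral part of Theorem~\ref{t:ym}]
Set $\la_c:=e^{\ell(1/2)}$. By Lemma~\ref{l:pos}, the eigenvalues and resonances are exactly the points of $\Sigma$ with $b\ge1/2$. Parts (i) and (ii) now follow from Proposition~\ref{p:curve} and Lemma~\ref{l:bottom}, with $\mu^2=b(1-b)$ at $\la=e^{\ell(b)}$.

For (iii) use the variable $X=kx$ and the parameter $\Theta=\la^k$. The Rayleigh quotient becomes $\mathfrak q(\phi)/\int\rho_k\phi^2dX$, where
\[
\mathfrak q(\phi)=\int\phi_X^2+\big(1-2\sech^2(X-\log\Theta)\big)\phi^2\,dX,\qquad\rho_k=\big(k\sinh(X/k)\big)^{-2}.
\]
The form $\mathfrak q$ does not depend on $k$, and $\rho_{k+1}>\rho_k$. Take $\Theta=\Theta_k$, and let $\phi$ be the resonance, so that $\phi\simeq\sqrt X$ near zero. Let $\chi_\epsilon$ vanish for $X\le\epsilon$, equal $1$ for $X\ge1$, and be linear in $\log X$ in between. Then
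\[
\mathfrak q(\chi_\epsilon\phi)-\frac14\int\rho_{k+1}\chi_\epsilon^2\phi^2=\int(\chi_\epsilon')^2\phi^2-\frac14\int(\rho_{k+1}-\rho_k)\chi_\epsilon^2\phi^2 .
\]
The first term on the right is $O(1/|\log\epsilon|)$, so the sum is negative for small $\epsilon$. Thus class $k+1$ has an eigenvalue at $\Theta=\Theta_k$, which means $\Theta_{k+1}<\Theta_k$.
\end{proof}

\section{The Fermi golden rule}\label{s:fgr}

We use $b\in(0,1)$ as the parameter and put
\[
\ell=\ell(b),\qquad\mu^2=b(1-b),\qquad p_n:=p(\,\cdot\,;n^2\mu^2,\ell).
\]
Let $b_n\in[1/2,1)$ solve $n^2b_n(1-b_n)=1/4$, so that $\la_n=e^{\ell(b_n)}$.

Inserting the formal series $\psi=Q+\sum_{n\ge1}z^n\phi_n$, $z=e^{i\mu t}$, into \eqref{eq} leads to $\phi_1=p_1$ and, for $n\ge2$,
\begin{equation}\label{hier}
L_{n^2\mu^2}\phi_n=F_n:=-[z^n]\,W'\Big(Q+\sum_{m<n}z^m\phi_m\Big).
\end{equation}
Here $[z^n]$ denotes the Taylor coefficient. For $b>b_n$, Section~\ref{s:spec} shows that $n^2\mu^2$ is in the resolvent set, and we let $\phi_n$ be the solution in $L^2(\rho\,dx)$. Then $F_n$ is defined for $b>b_{n-1}$, and we set
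\begin{equation}\label{Gamma}
\Gamma_n:=\int_0^\infty F_n\,p_n\,dx,\qquad b_{n-1}<b<1 .
\end{equation}

\begin{prop}\label{p:fgr}
For every $n\ge2$, the function $\Gamma_n$ is real analytic on $(b_{n-1},1)$ and has finitely many zeros in $(b_{n-1},b_n]$.
\end{prop}

Consequently the set
\[
\ZZ:=\bigcup_{N\ge2}\Big(\{\la_N\}\cup\{\la\in(\la_{N-1},\la_N):\Gamma_N=0\}\Big)
\]
has finitely many points in each bounded interval.

Say that a family of continuous functions of $x$ is of class $\mathcal A_j$ near a parameter value if it extends holomorphically to a complex neighborhood, with a uniform bound $Ce^{-jkx}$ on $(0,\infty)$. By Lemma~\ref{l:ode}, each $p_n$ is of class $\mathcal A_1$ near every $b\in(0,1)$. The functions $W^{(j)}(Q)$ are of class $\mathcal A_0$. We begin with the coupling of three linear waves.

\begin{lem}\label{l:three}
For $n\ge2$, the function
\[
\Xi_n(b):=\int_0^\infty W'''(Q)\,p_1\,p_{n-1}\,p_n\,dx
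\]
is real analytic on $(0,1)$ and is not identically zero.
\end{lem}

\begin{proof}
The integrand is of class $\mathcal A_3$, which gives analyticity. As $b\to0$ we have $\ell\to0$ and $\mu\to0$ by Proposition~\ref{p:curve}. So every $p_m$ tends to the same positive multiple $C\zeta$ of the zero mode at $\ell=0$, and it is dominated by a multiple of $(1+|\log x|)e^{-kx}$. Let $\alpha$ be the equator value $\pi/2$, respectively $1$. Using $Q_x=-kg(Q)$ and the identity $g^2W'''=k^2(g^3g'')'$, we get
\[
C^{-3}\lim_{b\to0}\Xi_n=\int_0^\infty W'''(Q)g(Q)^3dx=\frac1k\int_0^\alpha W'''g^2\,d\psi=k\,g(\alpha)^3g''(\alpha)\ne0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fgr}]
Let $0<\re\beta<1$ and $\WW(\beta,\ell)\ne0$. With $p=p(\,\cdot\,;\beta(1-\beta),\ell)$ define
\[
\mathcal G_\beta F(x):=\frac1{\WW(\beta,\ell)}\Big(p(x)\int_0^xf_\beta F+f_\beta(x)\int_x^\infty pF\Big).
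\]
Both $p$ and $f_\beta$ are bounded near $x=0$. By Lemma~\ref{l:ode}, $\mathcal G_\beta$ maps $\mathcal A_2$ to $\mathcal A_1$ whenever $\beta$ and $\ell$ depend holomorphically on the parameter.

For $b>b_m$ and $m\ge2$ we have $\phi_m=\mathcal G_{1/2+\kappa_m}F_m$, where $\kappa_m:=(1/4-m^2\mu^2)^{1/2}$. Each term of $F_m$ contains at least two of the factors $\phi_1,\dots,\phi_{m-1}$. By induction, $F_m\in\mathcal A_2$ near every $b>b_{m-1}$ and $\phi_m\in\mathcal A_1$ near every $b>b_m$. Hence $\Gamma_n$ is real analytic on $(b_{n-1},1)$.

We prove the statement about zeros by induction on $n$. For $n=2$ it follows from $\Gamma_2=-\frac12\Xi_2$ and Lemma~\ref{l:three}.

Let $n\ge3$. Since $b_{n-1}>1/2$, near $b_{n-1}$ the parameter $b$ is a holomorphic function of $\kappa^2$, where $\kappa:=\kappa_{n-1}$. The functions $\phi_1,\dots,\phi_{n-2}$, $F_{n-1}$ and $p_n$ are holomorphic in $b$ there, hence even in $\kappa$. There is no threshold resonance at $\la_{n-1}$, so $\WW_\pm:=\WW(\frac12\pm\kappa,\ell)$ does not vanish for small complex $\kappa$. Thus $\phi_{n-1}=\mathcal G_{1/2+\kappa}F_{n-1}$ and $\Gamma_n$ extend holomorphically to a neighborhood of $\kappa=0$.

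By \eqref{conn},
\[
\frac{f_{1/2+\kappa}}{\WW_+}-\frac{f_{1/2-\kappa}}{\WW_-}=-\frac{2\kappa}{\WW_+\WW_-}\,p_{n-1}.
\]
It follows that
\[
\phi_{n-1}(\kappa)-\phi_{n-1}(-\kappa)=-\frac{2\kappa}{\WW_+\WW_-}\,\Gamma_{n-1}\,p_{n-1}.
\]
The only term of $F_n$ that involves $\phi_{n-1}$ is $-W'''(Q)p_1\phi_{n-1}$. Therefore
\begin{equation}\label{cut}
\Gamma_n(\kappa)-\Gamma_n(-\kappa)=\frac{2\kappa}{\WW_+\WW_-}\,\Gamma_{n-1}\,\Xi_n .
\end{equation}
By the induction hypothesis and Lemma~\ref{l:three}, the right side is not identically zero. So $\Gamma_n$ is a nontrivial holomorphic function of $\kappa$, and it has no zeros for small $\kappa>0$. By analyticity in $b$, it has finitely many zeros in the remaining compact part of $(b_{n-1},b_n]$.
\end{proof}

\section{Linear estimates}\label{s:lin}

From now on $\la\ge0$ is fixed, and constants may depend on it. Let $P_c$ be the projection onto the continuous spectrum of $\LL$. Set
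\[
w(\om):=1\quad\text{if }\la\ne\la_c,\qquad w(\om):=1+|\om^2-\tfrac14|^{-1/2}\quad\text{if }\la=\la_c .
\]

\subsection{The resolvent}
For $\im\om<0$ let $K_\om(r,r')$ be the kernel of $(\LL-\om^2)^{-1}P_c$, and for real $\om$ take its boundary value. Write $\om^2=\frac14+\xi^2$ with $\im\xi\ge0$.

\begin{lem}\label{l:res}
For $-1\le\im\om\le0$,
\[
|K_\om(r,r')|\lesssim w(\re\om)\,\ang r\min(r,\ang\om^{-1}).
\]
\end{lem}

\begin{proof}
Let $r_<$ and $r_>$ be the smaller and the larger of $r,r'$. The resolvent of $-\partial_r^2+(k^2-\frac14)r^{-2}$ at $\xi^2$ has kernel $\frac{i\pi}2\sqrt{rr'}J_k(\xi r_<)H^{(1)}_k(\xi r_>)$. By the standard bounds on Bessel functions this is $O(\min(r_<,|\xi|^{-1}))$. That operator differs from $\LL-\frac14$ by an integrable potential. So for large $|\om|$ the Born series converges and obeys the same bound. The eigenfunction, if there is one, contributes $O(\min(r,1)|\om|^{-2})$.

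For bounded $\om$ put $b=\frac12-i\xi$. Viewing $p$ and $f_b$ as functions of $r$, the kernel of $(\LL-\om^2)^{-1}$ is $\WW^{-1}\sqrt{\sinh r\sinh r'}\,p(r_<)f_b(r_>)$. By Lemma~\ref{l:ode} and $k\ge1$, its modulus is at most a constant times
\begin{equation}\label{kernel}
|\WW|^{-1}\min(r_<,1)^{3/2}\min(r_>,1)^{-1/2}\ang{r_<}\,e^{-|r-r'|\im\xi}\lesssim|\WW|^{-1}r .
\end{equation}
By Section~\ref{s:spec} and the discussion after \eqref{conn}, $|\WW|^{-1}\lesssim w(\re\om)$ away from $\om=\pm\mu$. Near $\pm\mu$ the kernel $K_\om$ is holomorphic, and we apply the maximum principle on small circles.
\end{proof}

For $\om>1/2$ let $e(r,\om)$ be the multiple of $\sqrt{\sinh r}\,p(r;\om^2)$ that oscillates at infinity with amplitude $(2\om/\pi|\xi|)^{1/2}$. The distorted Fourier transform $\FF f(\om):=\int e(r,\om)f(r)\,dr$ is unitary from $P_cL^2$ to $L^2((1/2,\infty),d\om)$. By Stone's formula, $|e(r,\om)e(r',\om)|=\frac{2\om}\pi|\im K_\om(r,r')|$. Take the supremum over $r'$ and use $w|\xi|\lesssim\om$. This gives
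\begin{equation}\label{ebd}
|e(r,\om)|\lesssim w(\om)^{1/2}\ang r\min(\om r,1).
\end{equation}

\subsection{Function spaces}
For functions of $t$, with $\hat h(\om)=\int e^{-it\om}h\,dt$, put
\[
\|h\|_{\mathsf X}^2:=\int|\hat h|^2\ang\om^{1/2}w^{-1}d\om,\qquad\|h\|_{\mathsf Y}^2:=\int|\hat h|^2w\,d\om .
\]
When $\la\ne\la_c$ these spaces are $H^{1/4}$ and $L^2$.

\begin{lem}\label{l:time}
We have $\mathsf X\subset L^4$, $L^2\cap L^{4/3}\subset\mathsf Y$, and $\|h_1h_2\|_{\mathsf Y}\lesssim\|h_1\|_{\mathsf X}\|h_2\|_{\mathsf X}$. Multiplication by the indicator $1_I$ of an interval is bounded on $\mathsf Y$, uniformly in $I$. It tends strongly to zero when $|I|\to0$ or $I$ recedes to infinity.
\end{lem}

\begin{proof}
Only the case $\la=\la_c$ needs comment. Then
\[
\|h\|_{\mathsf Y}\simeq\|h\|_{L^2}+\sum_\pm\|e^{\pm it/2}h\|_{\dot H^{-1/4}} .
\]
Recall that $L^{4/3}\subset\dot H^{-1/4}$ and that indicators of intervals are uniformly bounded multipliers on $\dot H^{-1/4}$. With the density of $C_c^\infty$, this proves the statements about $\mathsf Y$ alone.

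Split $h\in\mathsf X$ as $h^\flat+h^\sharp$, where $h^\flat$ carries the frequencies within $1/10$ of $\pm1/2$. The embedding $\dot H^{1/4}\subset L^4$ gives $h^\flat\in L^4$ and $h^\sharp\in L^2\cap L^4$. The product $h_1^\flat h_2^\flat$ is in $L^2$, and its frequencies lie within $1/5$ of $\{0,\pm1\}$, where $w\lesssim1$. The other three products are in $L^2\cap L^{4/3}$.
\end{proof}

With $\sigma(r):=\ang r\sinh^{-5/2}r$, define
\begin{align*}
\|v\|_X&:=\Big(\int_0^\infty\sigma\,\|v(\cdot,r)\|_{\mathsf X}^2\,dr\Big)^{1/2}+\sup_{r>0}\frac{\|v(\cdot,r)\|_{\mathsf X}}{\sqrt{\sinh r}},\\
\|F\|_Y&:=\int_0^\infty\ang r\|F(\cdot,r)\|_{\mathsf Y}\,dr .
\end{align*}

\begin{prop}\label{p:lin}
Let $\vec v(0)\in P_c\HH$ and $F\in Y$. The solution of $v_{tt}+\LL v=P_cF$ satisfies $\vec v\in C(\R;\HH)$ and
\begin{equation}\label{lin}
\sup_t\|\vec v(t)\|_\HH+\|v\|_X\lesssim\|\vec v(0)\|_\HH+\|F\|_Y .
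\end{equation}
If $\la\ne\la_c$, the right side also controls $\sup_r\ang r^{-1}\|v_t(\cdot,r)\|_{L^2}$. As $t\to\pm\infty$, $\vec v$ is asymptotic in $\HH$ to solutions of $v_{tt}+\LL_0v=0$.
\end{prop}

\begin{proof}
Put $\mathbf y:=\FF v_t+i\om\FF v$, so that $\|\mathbf y\|_{L^2}\simeq\|\vec v\|_\HH$. For $t\ge0$, Duhamel's formula reads
\begin{equation}\label{duh}
e^{-it\om}\mathbf y(t,\om)=\mathbf y(0,\om)+\int_0^\infty e(r,\om)\,\widehat{1_{[0,t]}F}(\om,r)\,dr ,
\end{equation}
and similarly for $t<0$. By \eqref{ebd} and Minkowski's inequality, the integral has $L^2_\om$ norm $\lesssim\|1_{[0,t]}F\|_Y$. Lemma~\ref{l:time} then gives the energy bound, continuity in $t$, and convergence of \eqref{duh} as $t\to\pm\infty$.

For the $X$ bound, let $A(r,\om):=\ang\om^{1/2}\ang r^2\min(r,\ang\om^{-1})^2$. Uniformly in $\om$,
\begin{equation}\label{A}
\int_0^\infty\sigma A\,dr\lesssim1,\qquad A\lesssim\sinh r .
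\end{equation}
If $F=0$, then $|\hat v(\pm\om,r)|\lesssim\om^{-1}|e(r,\om)\mathbf y(0,\om)|$ for $\om>1/2$, and $\hat v$ vanishes for $|\om|<1/2$. By \eqref{ebd},
\[
\|v(\cdot,r)\|_{\mathsf X}^2\lesssim\int A(r,\om)|\mathbf y(0,\om)|^2d\om,
\]
and \eqref{A} gives \eqref{lin}.

In general we may assume $F\in C_c^\infty$ by density. Then $v$ is the sum of the retarded solution $v^{\rm ret}$ and a homogeneous solution of energy norm $\lesssim\|\vec v(0)\|_\HH+\|F\|_Y$. Take the Fourier transform of $e^{-\epsilon t}v^{\rm ret}$ and let $\epsilon\to0$, using Lemma~\ref{l:res}. We obtain $\hat v^{\rm ret}(\om,r)=\int K_\om(r,r')\hat F(\om,r')\,dr'$. Hence
\[
\|v^{\rm ret}(\cdot,r)\|_{\mathsf X}\lesssim\int_0^\infty\Big(\int A(r,\om)\,w(\om)\,|\hat F(\om,r')|^2d\om\Big)^{1/2}dr' .
\]
Minkowski's inequality and \eqref{A} complete the proof of \eqref{lin}. The bound on $v_t$ follows in the same way from $|e|+|\om K_\om|\lesssim\ang r$, valid when $w=1$.

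We have shown that $v$ is asymptotic to a homogeneous $\LL$-wave $v_+$ in the range of $P_c$. If the distorted Fourier transform of $v_+$ has compact support in $(1/2,\infty)$, then $\|v_+(\cdot,r)\|_{L^2}\lesssim\ang r$. So $(\LL-\LL_0)v_+$ lies in the space $Y$ associated with $\LL_0$. What we have proved, applied with $\la=0$, shows that $v_+$ is asymptotic to an $\LL_0$-wave. The general case follows by density, since both flows are uniformly bounded on $\HH$. The limit $t\to-\infty$ is the same.
\end{proof}

\section{Asymptotic stability}\label{s:nl}

\subsection{The Cauchy problem and the range $\la\le\la_c$}\label{s:cauchy}
For an interval $I$ set
\[
\|v\|_{S(I)}^2:=\int_0^\infty\sigma\,\|v(\cdot,r)\|^2_{L^2(I)\cap L^4(I)}\,dr,\qquad\|F\|_{Y(I)}:=\int_0^\infty\ang r\|F(\cdot,r)\|_{L^2(I)}\,dr .
\]
By a solution of \eqref{veq} we mean $\vec v\in C(I;\HH)$ that has finite $S$ norm on compact subintervals and satisfies Duhamel's formula.

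Let $|I|\le1$ and $t_0\in I$. Proposition~\ref{p:lin}, together with the oscillator equation for the eigenmode, shows that solutions of $v_{tt}+\LL v=F$ satisfy
\[
\sup_I\|\vec v\|_\HH+\|v\|_{S(I)}\lesssim\|\vec v(t_0)\|_\HH+\|F\|_{Y(I)} .
\]
By \eqref{Nlip},
\[
\|\NN(v)-\NN(\tilde v)\|_{Y(I)}\lesssim\big(\|v\|_{S(I)}+\|\tilde v\|_{S(I)}\big)\|v-\tilde v\|_{S(I)} .
\]
So small data have solutions on unit intervals, by contraction. Solutions are unique, because the $S$ norm is small on short intervals.

\begin{proof}[Proof of Theorem~\ref{t:stab} for $\la\le\la_c$]
Here $P_c$ is the identity. Write
\[
\NN(v)=-\tfrac12W'''(Q)\sinh^{-5/2}r\;v^2+\NN_3(v).
\]
For $v,\tilde v$ in a bounded subset of $H^1_0$,
\[
|\NN_3(v)-\NN_3(\tilde v)|\lesssim\sinh^{-3}r\,(|v|+|\tilde v|)^2|v-\tilde v| .
\]
Let $\|v\|_*$ be the left side of \eqref{lin}. The quadratic term is handled by the product estimate of Lemma~\ref{l:time}. The cubic term is estimated in $L^2_t\cap L^{4/3}_t$, using that $v/\sqrt{\sinh r}$ is bounded by $C\|v\|_*$ in $L_t^\infty\cap L^4_t$ for each $r$. This gives, on the unit ball,
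\[
\|\NN(v)-\NN(\tilde v)\|_Y\lesssim(\|v\|_*+\|\tilde v\|_*)\|v-\tilde v\|_* .
\]
By Proposition~\ref{p:lin} and contraction there is a global solution with $\|v\|_*\lesssim\de$. It scatters, since $\NN(v)\in Y$.
\end{proof}

Now let $\la>\la_c$, and let $\mathcal E_{\rm lin}:=\frac12\|v_t\|^2_{L^2}+\frac12\ang{\LL v,v}$. The identity $[\mathcal E_{\rm lin}]_{t_1}^{t_2}=\iint Fv_t$ extends by density to $F\in Y([t_1,t_2])$, thanks to the bound on $v_t$ in Proposition~\ref{p:lin}. Take $F=\NN(v)$ and apply the chain rule in $t$ for almost every $r$. We find that
\begin{multline}\label{energy}
\mathcal E_{\rm lin}+\int_0^\infty\Big(W(Q+u)-W(Q)-W'(Q)u-\tfrac12W''(Q)u^2\Big)\frac{dr}{\sinh r}\\
=\mathcal E_{\rm lin}+O(\|v\|_{H^1}^3)
\end{multline}
is conserved. Therefore small solutions are global, and
\begin{equation}\label{orb}
\sup_t\|\vec v(t)\|_\HH\lesssim\de .
\end{equation}

\subsection{The refined profile}\label{s:profile}
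Assume from now on that $\la\in(\la_{N-1},\la_N)\setminus\ZZ$. Thus $(N-1)\mu<1/2<N\mu$ and $\Gamma_N\ne0$. Let $\fy:=\sqrt{\sinh r}\,p_1$ be the eigenfunction of $\LL$.

Let $\mathcal S$ be the space of real functions that are $O(e^{-\epsilon r})$ on $(0,\infty)$ for some $\epsilon>0$. Let $\mathcal D$ consist of those $f$ in the domain of $\LL$ with $\LL f\in\mathcal S$ and $\min(r,1)^{-3/2}f\in\mathcal S$. Then $\fy\in\mathcal D$. By \eqref{kernel}, $(\LL-\om^2)^{-1}P_c$ maps $\mathcal S$ to $\mathcal D$ for $0\le\om<1/2$; at $\om=\mu$ use Cauchy's formula.

\begin{lem}\label{l:profile}
There are a real polynomial $\Omega^2=\mu^2+\sum_{j\ge1}c_j|z|^{2j}$, a function $G\in\mathcal S$ with $\FF G(N\mu)\ne0$, and a polynomial
\[
\Phi(z)=(z+\bar z)\fy+\sum_{2\le m+n\le N}z^m\bar z^n\Phi_{mn},\qquad\Phi_{mn}=\Phi_{nm}\in\mathcal D,
\]
with the following property. If $\Lambda:=i\Omega(z\partial_z-\bar z\partial_{\bar z})$, then for small $z\in\mathbb C$
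\begin{equation}\label{prof}
\Lambda^2\Phi+\LL\Phi-\NN(\Phi)=-(z^N+\bar z^N)G+O(|z|^{N+1}e^{-\epsilon r}).
\end{equation}
\end{lem}

\begin{proof}
Put $\Phi_{10}=\Phi_{01}=\fy$. The coefficient of $z^m\bar z^n$ on the left of \eqref{prof} vanishes if
\[
\big(\LL-(m-n)^2\mu^2\big)\Phi_{mn}=(m-n)^2\sum_{j\ge1}c_j\Phi_{m-j,n-j}+[z^m\bar z^n]\,\NN(\Phi).
\]
We solve these equations by induction on $m+n$. The last term involves only coefficients of lower degree. It lies in $\mathcal S$, because $f/\sqrt{\sinh r}=O(\min(r,1))$ for $f\in\mathcal D$. The same bound controls the Taylor remainder in \eqref{prof}.

If $|m-n|=1$, choose $c_{\min(m,n)}$ to make the right side orthogonal to $\fy$. If $|m-n|\ne1$ and $|m-n|<N$, the operator on the left is invertible. There remain $(m,n)=(N,0)$ and $(0,N)$. We set $\Phi_{N0}=\Phi_{0N}=0$ and $G:=[z^N]\NN(\Phi)$.

The equations with $n=0$ are those of \eqref{hier}. So $\Phi_{m0}=\sqrt{\sinh r}\,\phi_m$ for $m<N$, and $G=\sinh^{-3/2}r\,F_N$. Since $|dx|=dr/\sinh r$, the number $\FF G(N\mu)$ is a nonzero multiple of $\Gamma_N$.
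\end{proof}

\subsection{Radiative damping}

\begin{proof}[Proof of Theorem~\ref{t:stab} for $\la>\la_c$]
By time reversal it is enough to consider $t\ge0$.

\emph{Step 1: decomposition.} Let $\vec\Phi:=(\Phi,\Lambda\Phi)$. Pairing both components with $\fy$ gives the map
\[
z\mapsto2\|\fy\|^2_{L^2}(\re z,-\mu\im z)+O(|z|^2),
\]
which is a diffeomorphism near $0$. By \eqref{orb} we can therefore write, for all $t$,
\[
\vec v=\vec\Phi(z(t))+\vec\eta,\qquad\vec\eta=(\eta_1,\eta_2)\in P_c\HH,\qquad|z|+\|\vec\eta\|_\HH\lesssim\de,
\]
with $z\in H^1_{\rm loc}$. Put $\vartheta:=\dot z-i\Omega z$. Then \eqref{veq} and \eqref{prof} give
\begin{equation}\label{eta}
\begin{aligned}
\partial_t\eta_1&=\eta_2-d\Phi(z)\vartheta,\\
\partial_t\eta_2&=-\LL\eta_1-d(\Lambda\Phi)(z)\vartheta+(z^N+\bar z^N)G+\mathcal R,
\end{aligned}
\end{equation}
where $\mathcal R=\NN(\Phi+\eta_1)-\NN(\Phi)+O(|z|^{N+1}e^{-\epsilon r})$.

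On $I=[0,T]$ define
\[
Z:=\|z^N\|_{L^2(I)},\qquad M:=\|\eta_1\|_{S(I)},\qquad D:=\de(Z+M)+M^2 .
\]
These are finite and continuous in $T$. All constants below are independent of $T$. From \eqref{Nlip}, the bound $|\Phi|\lesssim\de\min(r,1)^{3/2}$ and the Cauchy--Schwarz inequality, we get $\|\mathcal R\|_{Y(I)}\lesssim D$. Pairing \eqref{eta} with $\fy$ then yields
\begin{equation}\label{mod}
\|\vartheta\|_{L^2(I)}\lesssim Z+D .
\end{equation}

\emph{Step 2: the radiation.} Apply $P_c$ to \eqref{eta}. It annihilates the linear part of $\vec\Phi$. So the terms containing $\vartheta$ become finite sums of terms $\theta(t)\chi(r)$, with $\chi\in P_c\mathcal D$ and $\|\theta\|_{L^2(I)}\lesssim\de\|\vartheta\|_{L^2(I)}\lesssim D$.

In the second equation such a term is a source in $Y(I)$. For a term $\theta\chi$ in the first equation, let $\gamma$ solve $\dot\gamma+\gamma=\theta$ with $\gamma(0)=0$, so that $\|\gamma\|_{H^1(I)}\lesssim\|\theta\|_{L^2(I)}$. The contribution of this term to $\vec\eta$ is $(\tilde v+\gamma\chi,\tilde v_t-\gamma\chi)$, where $\tilde v$ has zero data and solves
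\[
\tilde v_{tt}+\LL\tilde v=\dot\gamma\chi-\gamma\LL\chi .
\]
This source is again in $Y(I)$.

Write $\vec\eta=\vec\eta^{\,G}+\vec\eta^{\,*}$, where $\vec\eta^{\,G}$ is the linear solution with zero data and source $(z^N+\bar z^N)P_cG$. Proposition~\ref{p:lin} gives
\begin{equation}\label{split}
\begin{aligned}
\sup_I\|\vec\eta^{\,G}\|_\HH+\|\eta^G_1\|_{S(I)}&\lesssim Z,\\
\sup_I\|\vec\eta^{\,*}\|_\HH+\|\eta_1^*\|_{S(I)}&\lesssim\|\vec\eta(0)\|_\HH+D .
\end{aligned}
\end{equation}
In particular $M\lesssim\de+Z+D$. Since $\|\vec\eta(T)\|_\HH\lesssim\de$ by conservation of energy, we also have
\begin{equation}\label{upper}
\|\vec\eta^{\,G}(T)\|_\HH\lesssim\de+D .
\end{equation}

\emph{Step 3: a lower bound for the radiated energy.} Let $h:=1_Iz^N$. By \eqref{duh},
\[
\|\vec\eta^{\,G}(T)\|_\HH\simeq\big\|\FF G\cdot\big(\hat h+\hat{\bar h}\big)\big\|_{L^2(1/2,\infty)} .
\]
The function $\FF G$ is continuous. By Lemma~\ref{l:profile}, $|\FF G|\gtrsim1$ on some open interval $\mathcal I\subset(1/2,\infty)$ containing $N\mu$.

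On $I$ we have
\[
(\partial_t-iN\mu)z^N=iN(\Omega-\mu)z^N+Nz^{N-1}\vartheta=:j .
\]
Since $N\ge2$, \eqref{mod} gives $\|j\|_{L^2(I)}\lesssim D$. Integration by parts shows that
\[
|\om-N\mu|\,|\hat h(\om)|\le|\widehat{1_Ij}(\om)|+C\de^N .
\]
Hence $\|\hat h\|_{L^2(\R\setminus\mathcal I)}\lesssim D+\de^N$. As $|\hat{\bar h}(\om)|=|\hat h(-\om)|$, the same bound holds for $\|\hat{\bar h}\|_{L^2(\mathcal I)}$. By Plancherel's theorem and \eqref{upper},
\[
Z\lesssim\|\vec\eta^{\,G}(T)\|_\HH+D+\de^N\lesssim\de+D .
\]

\emph{Step 4: conclusion.} We have shown that
\[
Z+M\le C\de+C\de(Z+M)+CM^2 .
\]
For small $\de$, continuity in $T$ gives
\begin{equation}\label{final}
\|z^N\|_{L^2(0,\infty)}+\|\eta_1\|_{S([0,\infty))}\lesssim\de .
\end{equation}
Thus $z^N$ and the functions $\gamma$ of Step 2 belong to $H^1(0,\infty)$, so they tend to zero. In particular $\vec\Phi(z(t))\to0$ in $\HH$. All the sources in Step 2 belong to $Y([0,\infty))$. By Proposition~\ref{p:lin}, $\vec\eta$ is asymptotic to an $\LL_0$-wave, and hence so is $\vec v$.
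\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:life}]
Let $\mathcal E_d:=\frac12(\dot a^2+\mu^2a^2)$, so that $\mathcal E_d\simeq|z|^2$ and $\mathcal E_d(0)\simeq\de^2$. Before time $T_\de$ we have $|z|\gtrsim\de$. So \eqref{final} gives $T_\de\,\de^{2N}\lesssim\de^2$, which is the upper bound.

For the lower bound, note that $P_c\vec\Phi(z)=O(\de^2)$ and $P_c\vec v(0)=0$, so $\|\vec\eta(0)\|_\HH\lesssim\de^2$. Also $D\lesssim\de^2$ by \eqref{final}. Hence \eqref{split} yields
\[
\|P_c\vec v(T)\|_\HH\lesssim\de^2+Z\lesssim\de^2+T^{1/2}\de^N .
\]
Conservation of \eqref{energy} now gives
\[
\de^2\simeq\mathcal E_d(0)-\mathcal E_d(T_\de)\lesssim\|P_c\vec v(T_\de)\|_\HH^2+\de^3\lesssim\de^3+T_\de\,\de^{2N}.
\]
For small $\de$ this is the lower bound.
\end{proof}

Sections~\ref{s:fgr}--\ref{s:nl} apply to both choices of $g$, so Theorem~\ref{t:ym} is proved as well.

\end{document}
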